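\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,dsfont}
\usepackage[left=2cm,right=2cm,top=3.5cm,bottom=3.5cm]{geometry}
\usepackage[framemethod=tikz]{mdframed}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\ep}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vU}{\mathbf{U}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\vE}{\mathbf{E}}
\newcommand{\vY}{\mathbf{Y}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\bfphi}{\boldsymbol{\varphi}}
\newcommand{\Ome}{\Omega_\ep}
\newcommand{\RR}{\mathbb{R}}
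\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ov}[1]{\overline{#1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathds{1}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\aleq}{\lesssim}

\mdfdefinestyle{MyFrame}{linecolor=black,outerlinewidth=1pt,roundcorner=5pt,
innertopmargin=\baselineskip,innerbottommargin=\baselineskip}

\begin{document}

\title{Nearly incompressible liquids with many gas bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study weak solutions of the three--dimensional compressible Navier--Stokes system for a liquid at Mach number $\ep$ containing about $1/\ep$ gas bubbles, which are free to deform, split, and merge. We prove that the limit $\ep \to 0$ is the nonlinear model of van Wijngaarden and of Caflisch, Miksis, Papanicolaou, and Ting, a wave equation coupled to the Rayleigh--Plesset equation, as long as this model has a classical solution.
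\end{abstract}

\section{Introduction}
\label{P}

We study the propagation of sound through a liquid carrying a cloud of small gas bubbles. The standard model couples the wave equation for the pressure to the Rayleigh--Plesset equation for the radii. It was proposed by van Wijngaarden \cite{vW} and derived formally by Caflisch, Miksis, Papanicolaou, and Ting \cite{CMPT} for bubbles that are constrained to be spherical. Our aim is to derive it rigorously from the Navier--Stokes system, for oscillations of finite amplitude and with no such constraint.

We take the size of a bubble as the unit of length and write $\ep$ for the Mach number of the liquid. A bubble oscillates with a period of order one, and the corresponding wavelength is of order $1/\ep$. The container is therefore
\begin{equation} \label{P1}
\Ome = \ep^{-1} \Omega, \quad \Omega \subset \RR^3 \ \mbox{a smooth bounded domain},
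\end{equation}
and $y = \ep x \in \Omega$ is the macroscopic variable. The density $\vr$ of the liquid, the rescaled density $n$ of the gas, and the velocity $\vu$ satisfy
\begin{align}
\partial_t \vr + \Div(\vr \vu) = 0, \qquad \partial_t n + \Div (n \vu) &= 0, \qquad m = \vr + \delta n, \label{P2} \\
\partial_t (m \vu) + \Div (m \vu \otimes \vu) + \nabla \Big( \frac{1}{\ep^2} p(\vr) + q(n) \Big) &= \Div \mathbb{S}(\nabla \vu) \label{P3}
\end{align}
in $(0,T) \times \Ome$, where
\begin{equation} \label{P4}
\mathbb{S}(\nabla \vu) = \mu \Big( \nabla \vu + \nabla^t \vu - \frac23 \Div \vu \, \mathbb{I} \Big) + \eta \Div \vu \, \mathbb{I}, \qquad \vu|_{\partial \Ome} = 0.
\end{equation}
Here $\mu > 0$ and $\eta \geq 0$ are fixed, and we set $\nu = \frac43 \mu + \eta$. The gas is light: the density ratio $\delta = \delta(\ep)$ lies in $(0, \ep]$. The two fluids initially occupy disjoint sets, and we shall see that they continue to do so. Thus \eqref{P2}--\eqref{P4} describes a two--phase flow with free interfaces.

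The pressure laws $p, q \in C^1[0,\infty) \cap C^2(0,\infty)$ are such that
\begin{align}
&p(0) = p(1) = 0, \quad p'(1) = 1, \quad p < 0 \ \mbox{in}\ (0,1), \quad p > 0 \ \mbox{in}\ (1,\infty), \label{P5} \\
&q(0) = 0, \quad q' > 0 \ \mbox{in}\ (0,\infty), \quad \int_0^1 q(z) z^{-2} \dd z < \infty, \label{P6} \\
&p(z) \approx z^\gamma, \quad q(z) \approx z^\beta \quad \mbox{for large}\ z, \quad \gamma, \beta \geq 2, \label{P7}
\end{align}
where $\approx$ means that the ratio is bounded above and below by positive constants. By \eqref{P5}, the liquid has unit density at zero pressure and resists stretching. An example is $p(\vr) = (\vr^7 - \vr^2)/5$. The gas may obey any smooth positive law with $q' > 0$, say $q(n) = n^{7/5}$, on a prescribed compact range of positive densities, and only such a range enters the limit.

\subsection{Clouds of bubbles}

For each $\ep$ we are given distinct centres $y_1, \dots, y_{N}$, $N = N(\ep)$, in a fixed compact set $K \subset \Omega$, and we write $x_i = y_i/\ep$. To allow for bubbles of different sizes, each centre carries a label $\xi_i$ in a compact metric space $\Xi$ endowed with a finite Borel measure ${\rm d}\xi$. In the monodisperse case, $\Xi$ is a point.

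\begin{Definition}[\bf Admissible cloud] \label{DP1}
The family $(y_i, \xi_i)$ is an \emph{admissible cloud with density} $f \in C(\Ov\Omega \times \Xi)$, $f \geq 0$, ${\rm supp}\, f \subset K \times \Xi$, if:
\begin{itemize}
\item {\bf (B1)} The measures $\ep \sum_{i} \delta_{(y_i, \xi_i)}$ converge weakly to $f \dd y \dd \xi$ as $\ep \to 0$.
\item {\bf (B2)} The bubbles do not cluster:
\[
\lim_{\ell \to 0} \, \limsup_{\ep \to 0} \, \max_{i} \sum_{j \ne i, \ |y_i - y_j| \leq \ell} \frac{\ep}{|y_i - y_j|} = 0.
\]
\end{itemize}
\end{Definition}

The volume fraction of the gas is then of order $\ep^2$, while its Newtonian capacity in the variable $y$ is of order one. This is the scaling of \cite{CMPT}. Well separated centres and independent random centres satisfy {\bf (B2)}, see Section \ref{A}.

\subsection{Weak solutions to the two--phase system}

The pressure potentials are
\[
H(\vr) = \vr \int_1^\vr \frac{p(z)}{z^2} \dd z \geq 0, \qquad Q(n) = n \int_0^n \frac{q(z)}{z^2} \dd z \geq 0, \qquad H(0) = Q(0) = 0.
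\]

\begin{Definition}[\bf Weak solution] \label{DP2}
A triple $(\vr, n, \vu)$ is a \emph{weak solution} of \eqref{P2}--\eqref{P4} with data $(\vr_0, n_0, \vu_0)$, $m_0 = \vr_0 + \delta n_0$, if it has the following properties.
\begin{itemize}
\item {\bf Integrability.} We have $\vr, n \geq 0$ and
\[
\vr \in L^\infty(0,T; L^\gamma(\Ome)), \quad n \in L^\infty(0,T; L^\beta(\Ome)), \quad \vu \in L^2(0,T; W^{1,2}_0(\Ome; \RR^3)).
\]
\item {\bf Equations of continuity.} For $z \in \{\vr, n\}$ and all $\varphi \in C^1_c([0,T) \times \Ov\Omega_\ep)$,
\begin{equation} \label{P8}
\int_0^T \!\! \int_{\Ome} z \, (\partial_t \varphi + \vu \cdot \nabla \varphi) \dd x \dd t = - \int_{\Ome} z_0 \varphi(0) \dd x.
\end{equation}
\item {\bf Momentum equation.} For all $\bfphi \in C^1_c([0,T) \times \Ome; \RR^3)$,
\begin{multline} \label{P9}
\int_0^T \!\! \int_{\Ome} \Big[ m \vu \cdot (\partial_t \bfphi + \vu \cdot \nabla \bfphi) + \Big( \frac{p(\vr)}{\ep^2} + q(n) \Big) \Div \bfphi - \mathbb{S}(\nabla \vu) : \nabla \bfphi \Big] \dd x \dd t \\
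= - \int_{\Ome} m_0 \vu_0 \cdot \bfphi(0) \dd x.
\end{multline}
\item {\bf Energy inequality.} For a.a. $\tau \in (0,T)$,
\begin{multline} \label{P10}
\int_{\Ome} \Big[ \frac12 m |\vu|^2 + \frac{H(\vr)}{\ep^2} + Q(n) \Big](\tau) \dd x + \int_0^\tau \!\! \int_{\Ome} \mathbb{S}(\nabla \vu) : \nabla \vu \dd x \dd t \\
\leq \int_{\Ome} \Big[ \frac12 m_0 |\vu_0|^2 + \frac{H(\vr_0)}{\ep^2} + Q(n_0) \Big] \dd x.
\end{multline}
\end{itemize}
\end{Definition}

Global weak solutions of two--fluid systems of this form were constructed by Vasseur, Wen, and Yu \cite{VWY} for power laws, and by Novotn\'y and Pokorn\'y \cite{NP} for general, possibly non--monotone, laws. For $\beta = \gamma$, the setting of \cite{NP} is reached by taking $\vr + \delta n/2$ and $\delta n/2$ as the two densities. No existence theorem is used below.

\subsection{Main result}

\subsubsection{The target system}

The unknowns are a velocity potential $\phi(t,y)$ and a radius $R(t,y,\xi) > 0$. The pressure is $P = - \partial_t \phi$. A given continuous function $M(y,\xi) > 0$ measures the amount of gas in a bubble. The equations read
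\begin{align}
\partial_t^2 \phi - \Delta_y \phi &= - \mathcal{S}, \qquad \mathcal{S} = \partial_t \int_\Xi \frac{4\pi}{3} R^3 f \dd \xi, \qquad \nabla_y \phi \cdot \mathbf{n}|_{\partial \Omega} = 0, \label{P11} \\
R \, \partial_t^2 R + \frac32 (\partial_t R)^2 + 3 \nu \frac{\partial_t R}{R} &= q \Big( \frac{M}{R^3} \Big) - P. \label{P12}
\end{align}
Differentiating \eqref{P11} in time gives the more familiar equation $\partial_t^2 P - \Delta_y P = \partial_t \mathcal{S}$. Note that $3\nu = 4 \mu$ if $\eta = 0$. For the polydisperse form of the model, see \cite{CP}. A solution is \emph{classical} if $\phi \in C^2([0,T] \times \Ov\Omega)$ and $R$, $\partial_t R$ are continuous on $[0,T] \times \Ov\Omega \times \Xi$. By \eqref{P12}, so are $\partial_t^2 R$ and $\partial_t^3 R$. Smooth data generate a classical solution locally in time (Lemma \ref{LA1}).

A classical solution predicts the positions of the bubbles and the density of the gas:
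\begin{align*}
R_i(t) &= R(t, y_i, \xi_i), & B_i(t) &= B(x_i, R_i(t)), & \cB_\ep(t) &= \textstyle\bigcup_i B_i(t), \\
\lambda_i &= 3 \dot R_i / R_i, & n_i &= M(y_i, \xi_i) / R_i^3, & n^*_\ep &= \textstyle\sum_i n_i \one_{B_i}.
\end{align*}
It also predicts the velocity $\vu^*_\ep = \nabla \Phi^*$, where
\begin{equation} \label{P13}
\Delta \Phi^* = \sum_i \lambda_i \one_{B_i} - \ep^2 \partial_t P(t, \ep x) - c(t) \ \mbox{in}\ \Ome, \qquad \nabla \Phi^* \cdot \mathbf{n}|_{\partial \Ome} = 0,
\end{equation}
and $c(t)$ is the constant that makes this problem solvable.

\subsubsection{Well--prepared initial data}

The initial data are \emph{well--prepared} if there are measurable sets $G_\ep \subset \Ome$ such that
\begin{equation} \label{P14}
\vr_{0,\ep} = (1 + \ep^2 P_{0,\ep}) \one_{\Ome \setminus G_\ep}, \qquad n_{0,\ep} = 0 \ \mbox{outside}\ G_\ep,
\end{equation}
where $P_{0,\ep}$ and $n_{0,\ep} \geq 0$ are uniformly bounded, $P_{0,\ep}(\cdot/\ep) \to P(0)$ in $L^2(\Omega)$, and
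\begin{equation} \label{P15}
\ep \, | G_\ep \triangle \cB_\ep(0) | + \ep \int_{\Ome} \Big( |n_{0,\ep} - n^*_\ep(0)|^2 + |\vu_{0,\ep} - \vu^*_\ep(0)|^2 \Big) \dd x \to 0.
\end{equation}
For instance, if $\phi(0) = 0$ and $\partial_t R(0) = 0$, then $\vu^*_\ep(0) = 0$. Spherical bubbles released from rest, out of equilibrium with the liquid, are therefore well--prepared.

\subsubsection{Convergence}

\begin{mdframed}[style=MyFrame]
\begin{Theorem}[\bf Effective equations of a bubbly liquid] \label{TP1}
Assume \eqref{P5}--\eqref{P7}, $\mu > 0$, $\eta \geq 0$, and $0 < \delta \leq \ep$. Let $(y_i, \xi_i)$ be an admissible cloud with density $f$, and let $(\phi, R)$ be a classical solution of \eqref{P11}, \eqref{P12} on $[0,T]$. Let $(\vr_\ep, n_\ep, \vu_\ep)$ be any weak solutions of \eqref{P2}--\eqref{P4} with well--prepared initial data.

Then, as $\ep \to 0$,
\begin{align}
\ep \, \big| \{ n_\ep > 0 \} \triangle \cB_\ep \big| + \ep \int_{\Ome} |n_\ep - n^*_\ep|^2 \dd x &\to 0 \ \mbox{in}\ L^\infty(0,T), \label{P16} \\
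\ep \int_{\Ome} m_\ep |\vu_\ep - \vu^*_\ep|^2 \dd x &\to 0 \ \mbox{in}\ L^\infty(0,T). \label{P17}
\end{align}
In the macroscopic variable, the pressure and the momentum satisfy
\begin{equation} \label{P18}
\Big[ \frac{p(\vr_\ep)}{\ep^2} + q(n_\ep) \Big] \Big(t, \frac{y}{\ep}\Big) \to P, \qquad \frac{1}{\ep} [ m_\ep \vu_\ep ] \Big(t, \frac{y}{\ep}\Big) \to \nabla_y \phi \quad \mbox{in}\ L^\infty(0,T; L^1(\Omega)).
\end{equation}
\end{Theorem}
\end{mdframed}

\begin{Remark}
If $f \dd y \dd \xi \ne 0$, then $\ep \approx 1/N$, so \eqref{P16} and \eqref{P17} say that the error per bubble vanishes. A vanishing fraction of the bubbles may behave in an arbitrary way. Our microscopic model has the same viscosity coefficients in both phases, and the proof uses this. Surface tension and heat conduction are not included.
\end{Remark}

To our knowledge, this is the first rigorous derivation of the nonlinear system \eqref{P11}, \eqref{P12}. The closest results we know start from linear acoustics with inclusions of fixed shape: Ammari and Zhang \cite{AZ} treat the frequency domain, and Mukherjee and Sini \cite{MS} the time domain. Nonlinear averaged models were derived by Bresch and Hillairet \cite{BH} and, for bubbly flows in one dimension, by Hillairet, Mathis, and Seguin \cite{HMS}. There the volume fraction obeys a first order relaxation law, and the inertial terms of \eqref{P12} are absent.

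Our method comes from Bella, Feireisl, and Oschmann \cite{BFO}, who showed that a nearly incompressible fluid does not feel fixed holes of vanishing capacity. They avoid pressure estimates by correcting the test function so that it is solenoidal in the fluid. They compensate for its large gradient by the smallness of the unbounded part of the density, and they identify the limit by weak--strong uniqueness. Fixed holes of critical size were treated in this way in \cite{BLMO}. We follow the same three steps, the last one in the relative energy form of \cite{FJN}.

The new difficulty is that the holes are unknown and merely measurable. A test function built on the predicted bubbles has divergence of order one wherever the true liquid enters them, and there the pressure is out of control. We therefore build the test function from the weak solution itself, so that its large divergence is carried by the true gas region. Fields of the form $\nabla \Delta^{-1} b(\vr)$, which we use for this purpose, are a basic tool in the existence theory of Lions \cite{L}. The weighted volume error for the interfaces and the slicing argument in Lemma \ref{LC1} are taken from Fischer and Hensel \cite{FH}.

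Section \ref{B} contains the uniform bounds and a reference flow built from $(\phi, R)$. Theorem \ref{TP1} is proved in Section \ref{C}. Section \ref{A} gives examples of admissible clouds and obtains the inviscid equations of \cite{CMPT}.

\section{Uniform bounds}
\label{B}

We drop the index $\ep$ and take $\ep$ small. Unless stated otherwise, integrals and the Lebesgue norms $\| \cdot \|_k$ are over $\Ome$, and $\phi$, $P$, $\mathcal{S}$ are evaluated at $(t, \ep x)$. The symbols $\aleq$, $O(\cdot)$, $o(\cdot)$ are uniform in $t$, $x$, $i$, and in the choice of the weak solution. We write $r_i = |x - x_i|$.

\subsection{The potential of the cloud}

By {\bf (B1)}, $N \aleq 1/\ep$. If $x_i$ is a centre nearest to $x$, then $r_j \geq |x_i - x_j|/2$ for all $j$. Hence {\bf (B2)} gives
\begin{equation} \label{B1}
\min_{i \ne j} |x_i - x_j| \to \infty, \qquad \sup_{x \in \RR^3} \sum_j \frac{1}{1 + r_j} \aleq 1.
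\end{equation}
Set
\[
h = \ep \one_{\Ome} + \sum_i \frac{1}{(1 + r_i)^2}, \qquad \cI[\varphi] = |x|^{-2} * \varphi .
\]
Recall that $\cI$ is a constant multiple of $(-\Delta)^{-1/2}$ on $\RR^3$.

\begin{Lemma} \label{LB1}
We have $h \aleq 1$ and $\| h \|_2^2 \aleq 1/\ep$. Moreover, for $v \in W^{1,2}(\RR^3)$, $\varphi \in L^2(\RR^3)$, and $2 \leq k \leq 6$,
\begin{equation} \label{B2}
\| h v \|_{L^2(\RR^3)} \aleq \| \nabla v \|_{L^2(\RR^3)}, \qquad \| \cI[h \varphi] \|_{L^k(\RR^3)} \aleq \| \varphi \|_{L^2(\RR^3)}.
\end{equation}
\end{Lemma}

\begin{proof}
The bound $h \aleq 1$ follows from \eqref{B1}. We claim that
\begin{equation} \label{B3}
\sup_{x' \in \RR^3} \int_{\RR^3} \frac{h^2(x)}{|x - x'|} \dd x \aleq 1.
\end{equation}
Let $d_{ij} = 1 + |x_i - x_j|$. If $r_i \leq r_j$, then $d_{ij} + r_i \leq 3 (1 + r_j)$. By symmetry,
\[
h^2 \aleq \ep^2 \one_{\Ome} + \sum_{i,j} \frac{1}{(1 + r_i)^2 (d_{ij} + r_i)^2}.
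\]
The first term has a bounded potential. By Newton's theorem, the term $(i,j)$ contributes
\[
4 \pi \int_0^\infty \frac{r^2 \dd r}{(1 + r)^2 (d_{ij} + r)^2 \max\{ r, |x' - x_i| \}} \aleq \frac{1}{d_{ij} (1 + |x' - x_i|)}.
\]
Summing over $j$ and then over $i$, we obtain \eqref{B3} from \eqref{B1}.

Taking $x' \in \Ome$ in \eqref{B3} gives the bound on $\| h \|_2$. By Schur's test with the weight $h$, \eqref{B3} also shows that $h (-\Delta)^{-1} h$ is bounded on $L^2(\RR^3)$. Hence so are $h (-\Delta)^{-1/2}$ and its adjoint, which is \eqref{B2} for $k = 2$. The case $k = 6$ is Sobolev's inequality, and the rest follows by interpolation.
\end{proof}

\subsection{The reference flow}

Let $A = 2 \max R$, $D_i = B(x_i, 3A)$, and $D = \bigcup_i D_i$. These balls are disjoint, $|D| \aleq 1/\ep$, and $\one_D \aleq h$. Fix $\omega \in C^\infty([0,\infty); [0,1])$ with $\omega = 1$ on $[0, \frac12]$ and $\omega = 0$ on $[1, \infty)$. Put
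\[
\zeta_i = \omega \Big( \frac{r_i}{2A} \Big), \quad \Ov\chi = \one_{\cB}, \quad \lambda = \sum_i \lambda_i \zeta_i, \quad \Ov n = 1 + \sum_i (n_i - 1) \zeta_i, \quad \Ov q = q(\Ov n).
\]
The functions $\lambda$ and $\Ov n$ are uniformly bounded and Lipschitz in $(t,x)$, and $\Ov n$ is bounded away from zero. The truncated Newtonian kernel
\begin{equation} \label{B4}
\Gamma_L(x) = - \frac{\omega(|x|/L)}{4 \pi |x|} \quad \mbox{satisfies} \quad \Delta \Gamma_L = \delta_0 - \kappa_L, \quad \kappa_L = L^{-3} \kappa(\cdot / L),
\end{equation}
where $\kappa$ is smooth, has integral one, and is supported in $\{ \frac12 \leq |x| \leq 1 \}$.

The flow around a single spherical bubble has the potential
\[
\psi_i = \frac{\dot R_i}{2 R_i} r_i^2 - \frac32 R_i \dot R_i \ \mbox{ if } r_i \leq R_i, \qquad \psi_i = - \frac{R_i^2 \dot R_i}{r_i} \ \mbox{ if } r_i > R_i.
\]
It is of class $C^{1,1}$ in $(t,x)$, and $\Delta \psi_i = \lambda_i \one_{B_i}$. For $L = \ell/\ep$ we define
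\begin{align*}
\Phi &= \phi + \sum_i \omega(r_i/L) \psi_i, \qquad \vU^0 = \nabla \Phi, \qquad \va = \partial_t \vU^0 + \vU^0 \cdot \nabla \vU^0, \\
\Pi &= - \partial_t \Phi - \frac12 |\nabla \Phi|^2 + \sum_i \frac{\ddot R_i}{2 R_i} (r_i^2 - R_i^2) \one_{B_i}.
\end{align*}
Both $\vU^0$ and $\Pi$ are Lipschitz in $(t,x)$, and
\begin{equation} \label{B5}
\va = - \nabla \Pi \quad \mbox{outside}\ \cB.
\end{equation}

\begin{Lemma} \label{LB2}
One can choose $\ell = \ell(\ep) \to 0$ with $L \to \infty$ so that
\begin{gather}
|\vU^0| + |\va| + |\nabla \Pi| \aleq h, \qquad |\nabla \vU^0| + |\Pi| + |\partial_t \Pi| \aleq 1, \label{B6} \\
\Div \vU^0 = \lambda \Ov\chi - \ep^2 \partial_t P + o(\ep^2), \qquad \vU^0 = \vu^* + o(\ep), \label{B7} \\
\| \Pi - P \|_2^2 + \| \partial_t (\Pi - P) \|_2^2 = o(\ep^{-3}), \qquad \| \vU^0 - \ep \nabla_y \phi \|_1 = o(\ep^{-2}), \label{B8} \\
\vU^0 = \nabla \psi_i + o(1) \ \mbox{in}\ D_i, \qquad |\nabla \Pi| + |\Ov q - \nu \lambda - \Pi| = o(1) \ \mbox{in}\ B_i. \label{B9}
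\end{gather}
\end{Lemma}

\begin{proof}
By \eqref{P11} and \eqref{B4},
\[
\Delta \Phi = \lambda \Ov\chi - \ep^2 \partial_t P + \ep^2 \mathcal{S}', \qquad \mathcal{S}'(t,y) = \mathcal{S}(t,y) - \ep \sum_i 4 \pi R_i^2 \dot R_i \, \kappa_\ell(y - y_i).
\]
For fixed $\ell$, the last term converges uniformly to $\kappa_\ell * \mathcal{S}$, by {\bf (B1)} and equicontinuity. Also $\kappa_\ell * \mathcal{S} \to \mathcal{S}$ uniformly as $\ell \to 0$. Hence $\mathcal{S}' = o(1)$ if $\ell(\ep) \to 0$ slowly enough. As a function of $y$, the difference $\Phi - \Phi^*$ solves the homogeneous Neumann problem in $\Omega$ whose right--hand side is $\mathcal{S}'$ minus its mean. Elliptic regularity gives $\nabla_y (\Phi - \Phi^*) = o(1)$, which proves \eqref{B7}.

For $k + l \leq 2$,
\begin{equation} \label{B10}
\big| \partial_t^k \nabla^l \big( \omega(r_j/L) \psi_j \big) \big| \aleq (1 + r_j)^{-1-l} \one_{\{ r_j \leq L \}}.
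\end{equation}
With \eqref{B1}, this yields \eqref{B6}, as well as $\| \vU^0 - \ep \nabla_y \phi \|_1 \aleq N L = o(\ep^{-2})$.

Let $x_i$ be a centre nearest to $x$. By {\bf (B2)}, the sum of \eqref{B10} over $j \ne i$ is $o(1)$. This gives the first part of \eqref{B9}, and
\[
|\Pi - P| + |\partial_t (\Pi - P)| \aleq o(1) + (1 + r_i)^{-1}.
\]
As $\sum_i \int (1 + r_i)^{-2} \aleq \ep^{-2}$, we obtain \eqref{B8}. Finally, in $B_i$,
\[
- \partial_t \psi_i - \frac12 |\nabla \psi_i|^2 + \frac{\ddot R_i}{2 R_i} (r_i^2 - R_i^2) = R_i \ddot R_i + \frac32 \dot R_i^2 .
\]
Therefore $\nabla \Pi = o(1)$ and $\Pi = P(t, y_i) + R_i \ddot R_i + \frac32 \dot R_i^2 + o(1)$ in $B_i$. By \eqref{P12}, the last expression is $q(n_i) - \nu \lambda_i + o(1)$.
\end{proof}

\subsection{Energy bounds and the two phases}

Extended by zero, $\vr$ and $n$ solve the equation of continuity in $\RR^3$ and belong to $L^\infty(0,T; L^2)$. We use the renormalization lemma of DiPerna and Lions \cite{DL}: if $z \in L^\infty(0,T;L^2)$ is a compactly supported solution with $\vu \in L^2(0,T;W^{1,2})$, then $z \in C([0,T]; L^1)$, and
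\[
\partial_t b(z) + \Div (b(z) \vu) = (b(z) - z b'(z)) \Div \vu
\]
for every $b \in C^1(\RR)$ with bounded derivative. Take $z = \vr - n$ and $b(z) = \sqrt{z^2 + k^{-2}}$, and let $k \to \infty$. It follows that $\int |\vr - n|$ is conserved. So is $\int (\vr + n)$, and the two agree at $t = 0$. Hence
\begin{equation} \label{B11}
\vr \, n = 0 \quad \mbox{a.e. in}\ (0,T) \times \Ome.
\end{equation}

Now let $b(\vr) = \omega(2 \vr)$, and introduce
\[
\chi = b(\vr), \qquad \tilde\chi = b(\vr) - \vr b'(\vr), \qquad \sigma = \vr - (1 - \chi), \qquad J = \{ \tfrac14 < \vr < \tfrac12 \}.
\]
The function $\chi$ marks the region free of liquid, and $\sigma$ is the excess density of the liquid. By \eqref{B11}, $\chi = 1$ wherever $n > 0$. The function $\tilde\chi$ is bounded, and $\tilde\chi = \chi \in \{0,1\}$ outside $J$. The equations
\begin{equation} \label{B12}
\partial_t \chi + \Div (\chi \vu) = \tilde\chi \Div \vu, \qquad \partial_t \sigma + \Div (\sigma \vu) = - (1 - \tilde\chi) \Div \vu
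\end{equation}
hold with Lipschitz test functions that need not vanish on $\partial \Ome$.

We split $\Ome$ into the set ${\rm ess} = \{ \frac12 \leq \vr \leq 2 \}$ and its complement ${\rm res}$. Hypotheses \eqref{P5} and \eqref{P7} imply
\begin{align}
\sigma = \vr - 1, \quad H(\vr) \approx \sigma^2, \quad H(\vr) = \tfrac12 \sigma^2 + O(|\sigma|^3), \quad p(\vr) &= \sigma + O(\sigma^2) && \mbox{on ess}, \label{B13} \\
|p(\vr)| + |\sigma| + \sigma^2 + (1 - \chi) + \one_J &\aleq H(\vr) && \mbox{on res}. \label{B14}
\end{align}
For \eqref{B14}, note that $H(\vr) \gtrsim \vr$ if $\vr \leq \frac12$, and that $\sigma = \vr$, $\chi = 1$ if $\vr \leq \frac14$.

By \eqref{P14}, \eqref{P15}, and Lemma \ref{LB2}, the initial energy and $\int n_0$ are $O(1/\ep)$. Thus \eqref{P10} gives $\int H(\vr) \aleq \ep$ and $\int Q(n) \aleq 1/\ep$. Since $n^2 \aleq n + Q(n)$ and $\delta \leq \ep$, we conclude that, for a.a. $t$,
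\begin{equation} \label{B15}
|J| + \| \sigma \|_2^2 + \| \delta n \|_2^2 + \| m \one_{\{ m > 2 \}} \|_2^2 \aleq \ep.
\end{equation}
For the last term we have used $m = 1 - \chi + \sigma + \delta n$.

\section{Convergence}
\label{C}

We compare the weak solution with the reference flow. All errors will be measured against the total energy, which is of order $1/\ep$.

\subsection{Distance between the interfaces}

Fix a smooth nondecreasing function $\Theta$ with $\Theta = -1$ on $[0, \frac12]$, $\Theta(1) = 0$, $\Theta'(1) > 0$, and $\Theta = 1$ on $[2, \infty)$. Let $\vartheta = \Theta(r_i/R_i)$ in $D_i$ and $\vartheta = 1$ outside $D$. Set
\[
g = \chi - \Ov\chi, \qquad \cV = \int g \vartheta, \qquad \cV_i = \int_{D_i} g \vartheta.
\]
Observe that $|g| \leq 1$ and $g \vartheta = |g| |\vartheta|$. In particular,
\begin{equation} \label{C1}
\int \chi \aleq \ep^{-1} + \cV.
\end{equation}

\begin{Lemma} \label{LC1}
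For all $v \in W^{1,2}(\RR^3)$,
\begin{equation} \label{C2}
\int h |g| |v| \aleq \cV^{1/2} \| \nabla v \|_{L^2(\RR^3)}.
\end{equation}
Moreover,
\begin{equation} \label{C3}
\| \cI[ \one_D |g| ] \|_2^2 \aleq \cV, \qquad \| \cI[ \one_{D_i} |g| ] \|_2^2 + \| g \|_{L^1(D_i)}^2 \aleq \cV_i.
\end{equation}
\end{Lemma}

\begin{proof}
Consider a radial segment crossing the annulus $\{ R_i/2 < r_i < 2 R_i \}$. Since $|g| \leq 1$, we have along this segment
\[
\Big( \int |g| \dd r \Big)^2 \leq 4 \int |g| \, |r - R_i| \dd r \aleq \int g \vartheta \dd r, \qquad \sup |v|^2 \aleq \int \big( |v|^2 + |\partial_r v|^2 \big) \dd r.
\]
We integrate over the directions. In the rest of $D_i$ we use $g^2 \leq g \vartheta$. The Cauchy--Schwarz inequality then gives
\begin{equation} \label{C4}
\int_{D_i} |g| |v| \aleq \cV_i^{1/2} \| v \|_{W^{1,2}(D_i)}.
\end{equation}
As $g^2 \leq g \vartheta$ also outside $D$, summation and \eqref{B2} yield \eqref{C2}. The bounds on $\cI$ in \eqref{C3} follow from \eqref{C2} and \eqref{C4} by duality. The remaining bound is \eqref{C4} with $v = 1$ on $D_i$.
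\end{proof}

\subsection{The test function}

Let $\Lambda = \dist(K, \partial \Omega)/(2\ep)$. We define
\begin{gather*}
\vU = \vU^0 + \vY, \qquad \vY = \vU^1 + \vU^2, \qquad \vw = \vu - \vU, \\
\vU^1 = \nabla \Gamma_\Lambda * (\lambda g) = \sum_i \lambda_i \vE_i, \quad \vE_i = \nabla \Gamma_\Lambda * (\zeta_i g), \qquad \vU^2 = - \omega \big( \dist(x, \partial \Ome) \big) \, \ep \nabla_y \phi.
\end{gather*}
The field $\vU^1$ moves the divergence from the predicted bubbles to the true ones. The field $\vU^2$ enforces $\vU = 0$ on $\partial \Ome$. It is supported in a boundary layer $\Sigma$ with $|\Sigma| \aleq \ep^{-2}$, and the Neumann condition in \eqref{P11} gives
\begin{equation} \label{C5}
|\vU^2| + |\nabla \vU^2| + |\partial_t \vU^2| \aleq \ep \one_\Sigma, \qquad |\Div \vU^2| \aleq \ep^2 \one_\Sigma.
\end{equation}
We shall use that $|\nabla^l \Gamma_\Lambda| \aleq |x|^{-1-l}$. By \eqref{B4} and the Calder\'on--Zygmund inequality, convolution with $\nabla^2 \Gamma_\Lambda$ is bounded on $L^k(\RR^3)$ for $1 < k < \infty$, uniformly in $\ep$.

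\begin{Lemma} \label{LC2}
We have
\begin{gather}
|\vU^1| + |\vY| \aleq h, \qquad \| \vU^1 \|_2^2 \aleq \cV, \qquad \| \vE_i \|_2^2 \aleq \cV_i, \qquad \| \vY \|_2^2 \aleq \cV + 1, \label{C6} \\
\Div \vU = \lambda \chi + \ep^2 s, \qquad |s| \aleq 1, \qquad \ep^2 \| s + \partial_t \Pi \|_2^2 \aleq \cV + o(\ep^{-1}). \label{C7}
\end{gather}
Moreover, $|\nabla \vU| \aleq 1 + Z$, where $Z \geq 0$ vanishes outside $D$ and $\| Z \|_{L^k(D_i)} \leq C(k)$ for every $k < \infty$.
\end{Lemma}

\begin{proof}
The bounds \eqref{C6} follow from $|\vE_i| \aleq \cI[\one_{D_i} |g|] \aleq (1 + r_i)^{-2}$, \eqref{C3}, and \eqref{C5}. Next, $\Div \vU^1 = \lambda g - \kappa_\Lambda * (\lambda g)$, where, by \eqref{C3},
\begin{equation} \label{C8}
|\kappa_\Lambda * (\lambda g)| \aleq \ep^3 \| g \|_{L^1(D)} \aleq \ep^2 \min \big\{ 1, (\ep \cV)^{1/2} \big\}.
\end{equation}
In view of \eqref{B7} and \eqref{C5}, the function $s$ defined by \eqref{C7} is bounded, and
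\[
|s + \partial_t P| \aleq o(1) + (\ep \cV)^{1/2} + \one_\Sigma.
\]
Since $|\Ome| \aleq \ep^{-3}$, the last bound in \eqref{C7} follows from \eqref{B8}. Finally, $|\nabla \vE_i| \aleq (1 + r_i)^{-3}$ outside $D_i$, so we may take $Z = \sum_i \one_{D_i} |\nabla \vE_i|$.
\end{proof}

In particular, $\vw \in L^2(0,T; W^{1,2}_0(\Ome;\RR^3))$. By \eqref{B2} and Sobolev's inequality,
\begin{equation} \label{C9}
\| h \vw \|_2^2 + \| \vw \|_6^2 + \| \vw \|_{L^3(D)}^2 + \sum_i \| \vw \|_{L^6(D_i)}^2 \aleq \| \nabla \vw \|_2^2.
\end{equation}

To differentiate $\vU$ in time we need an equation for $g$. We subtract the identities
\[
\partial_t \one_{B_i} + \Div (\one_{B_i} \nabla \psi_i) = \lambda_i \one_{B_i}
\]
from \eqref{B12} and obtain
\begin{equation} \label{C10}
\partial_t g + \Div \big( g \vU^0 + \chi \vv + \ve \big) = \tilde\chi \Div \vw + \lambda g + e_0,
\end{equation}
where
\[
\vv = \vu - \vU^0 = \vw + \vY, \qquad \ve = \sum_i \one_{B_i} (\vU^0 - \nabla \psi_i), \qquad e_0 = \tilde\chi \Div \vU - \lambda \chi.
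\]
By \eqref{B9} and \eqref{C7},
\begin{equation} \label{C11}
|\ve| \leq o(1) \one_D, \qquad |e_0| \aleq \one_J + \ep^2 \chi.
\end{equation}

\begin{Lemma} \label{LC3}
The field $\vb = \partial_t \vY + \vU^0 \cdot \nabla \vY$ satisfies, for a.a. $t$,
\[
\| \vb \|_2 \aleq \| \nabla \vw \|_2 + \cV^{1/2} + o(\ep^{-1/2}), \qquad \| \vb \|_3 \aleq \| \nabla \vw \|_2 + \ep^{-1/2}.
\]
\end{Lemma}

\begin{proof}
By \eqref{C5}, the contribution of $\vU^2$ is $O(1)$ in both norms. Multiplying \eqref{C10} by $\lambda$, we get
\[
\partial_t (\lambda g) + \Div (\lambda g \vU^0) = - \Div \big( \lambda (\chi \vv + \ve) \big) + F, \qquad |F| \aleq \one_D \big( |g| + |\vv| + |\ve| + |\nabla \vw| + |e_0| \big).
\]
Consequently,
\begin{align*}
(\partial_t + \vU^0 \cdot \nabla) \vU^1 (x) = {} & \int \nabla^2 \Gamma_\Lambda(x - x') \big( \vU^0(x) - \vU^0(x') \big) (\lambda g)(x') \dd x' \\
& - \nabla^2 \Gamma_\Lambda * \big( \lambda (\chi \vv + \ve) \big) + \nabla \Gamma_\Lambda * F.
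\end{align*}
As $\nabla \vU^0$ is bounded, the first term is $\aleq \cI[\one_D |g|]$. The third is $\aleq \cI[|F|]$. Using \eqref{C3}, \eqref{B2}, and the Calder\'on--Zygmund inequality, we bound the $L^2$ norm of the sum by a multiple of
\[
\cV^{1/2} + \big\| \, |\vv| + |\ve| + |\nabla \vw| + |e_0| \, \big\|_{L^2(D)}.
\]
The first claim now follows from \eqref{C6}, \eqref{C9}, \eqref{C11}, and \eqref{B15}. For the second we use \eqref{B2} with $k = 3$, \eqref{C9}, and the fact that $g$, $\vY$, $\ve$, $e_0$ are bounded while $|D| \aleq 1/\ep$.
\end{proof}

\subsection{The equation of continuity}

\begin{Lemma} \label{LC4}
The function $\cV$ is absolutely continuous, and
\[
\frac{{\rm d} \cV}{{\rm d} t} \aleq \cV + (\cV^{1/2} + 1) \| \nabla \vw \|_2 + o(\ep^{-1}).
\]
\end{Lemma}

\begin{proof}
We test \eqref{C10} with $\vartheta$ and subtract $\int \Ov\chi \Div (\vartheta \vv)$, which is zero because $\vartheta = 0$ on $\partial \cB$. As $\vv = \vw + \vU^1$ in $D$, the result is
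\begin{align*}
\frac{{\rm d} \cV}{{\rm d} t} = {} & \int \Big[ g \big( \partial_t \vartheta + \vU^0 \cdot \nabla \vartheta + \lambda \vartheta \big) + \ve \cdot \nabla \vartheta + e_0 \vartheta - \Ov\chi \vartheta \Div \vU^1 \Big] \\
& + \int \Big[ g \, \vw \cdot \nabla \vartheta + (g + \tilde\chi - \chi) \vartheta \Div \vw \Big] + \int g \, \vU^1 \cdot \nabla \vartheta.
\end{align*}
In $D_i$, the Lipschitz function $\partial_t \vartheta + \nabla \psi_i \cdot \nabla \vartheta$ vanishes on $\partial B_i$. By \eqref{B9}, therefore,
\[
|\partial_t \vartheta + \vU^0 \cdot \nabla \vartheta| \aleq |\vartheta| + o(1) \one_D.
\]
Together with \eqref{C11}, \eqref{C8}, \eqref{C1}, and \eqref{B15}, this bounds the first integral by a multiple of $\cV + o(\ep^{-1})$. By \eqref{C2} and \eqref{B15}, the second is $\aleq (\cV^{1/2} + \ep^{1/2}) \| \nabla \vw \|_2$.

In the third integral we insert $\vU^1 = \sum_j \lambda_j \vE_j$. The interactions of different bubbles are estimated by \eqref{C3} and \eqref{B1}:
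\[
\sum_{i \ne j} \int_{D_i} |g| |\vE_j| \aleq \sum_{i \ne j} \frac{\cV_i^{1/2} \cV_j^{1/2}}{|x_i - x_j|^2} \aleq \cV.
\]
For the self--interaction we note that $\vE_i$ is a gradient, and that $\Div \vE_i = g$ on $D_i \cap {\rm supp} \nabla \vartheta$. The stress tensor identity, used in this way by Brenier \cite{Br}, gives
\[
\int_{D_i} g \, \vE_i \cdot \nabla \vartheta = - \int_{D_i} \Big( \vE_i \otimes \vE_i - \frac12 |\vE_i|^2 \mathbb{I} \Big) : \nabla^2 \vartheta.
\]
By \eqref{C6}, this is $O(\cV_i)$.
\end{proof}

\subsection{The momentum equation and the energy inequality}

Write $Q(n | \Ov n) = Q(n) - Q(\Ov n) - Q'(\Ov n)(n - \Ov n)$. By \eqref{P6} and \eqref{P7},
\begin{equation} \label{C12}
|n - \Ov n|^2 + | q(n) - \Ov q - q'(\Ov n)(n - \Ov n) | \aleq Q(n | \Ov n).
\end{equation}
The relative energy is
\[
\cE = \int \Big[ \frac12 m |\vw|^2 + \Big( \frac{H(\vr)}{\ep^2} - \Pi \sigma + \frac{\ep^2}{2} \Pi^2 \Big) + \chi Q(n | \Ov n) \Big].
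\]
We compare it with the nonnegative quantity
\[
\cF = \cV + \int \big[ m |\vw|^2 + \chi Q(n | \Ov n) \big] + \frac{1}{\ep^2} \int_{\rm ess} |\sigma - \ep^2 \Pi|^2 + \frac{1}{\ep^2} \int_{\rm res} H(\vr).
\]
There are constants $c, C > 0$ such that
\begin{equation} \label{C13}
\cE + \cV \geq c \, \cF - C \ep.
\end{equation}
To see this, consider the middle term of $\cE$. On ${\rm res}$, it is at least $H(\vr)/(2\ep^2)$ by \eqref{B14}. On ${\rm ess}$ we use \eqref{B13} and fix a large constant $C_1$. Where $|\sigma| \leq C_1 \ep^2$, the term equals $|\sigma - \ep^2 \Pi|^2/(2 \ep^2) + O(\ep^4)$. Elsewhere it is $\gtrsim \sigma^2/\ep^2 \gtrsim |\sigma - \ep^2 \Pi|^2/\ep^2$.

\begin{Lemma} \label{LC5}
Let ${\rm D}_t = \partial_t + \vu \cdot \nabla$. For a.a. $\tau \in (0,T)$,
\begin{equation} \label{C14}
\cE(\tau) + \mu \int_0^\tau \| \nabla \vw \|_2^2 \dd t \leq \cE(0) + \sum_{k=1}^6 \int_0^\tau \cR_k \dd t,
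\end{equation}
where
\begin{align*}
\cR_1 &= - \int m \vw \cdot ({\rm D}_t \vU - \va), \\
\cR_2 &= \int \big[ (g - \sigma - \delta n) \va - \Ov\chi \nabla \Pi \big] \cdot \vw - \mu \int \curl \vU^2 \cdot \curl \vw, \\
\cR_3 &= \int \big[ \tilde\chi (\Ov q - \Pi) - \nu \Div \vU \big] \Div \vw, \\
\cR_4 &= - \int \Big[ \Big( \frac{p(\vr)}{\ep^2} - (1 - \chi) \Pi \Big) \Div \vU + (\sigma - \ep^2 \Pi) \partial_t \Pi \Big], \\
\cR_5 &= - \int \chi \Big[ (q(n) - \Ov q) \Div \vU + (n - \Ov n) \frac{q'(\Ov n)}{\Ov n} {\rm D}_t \Ov n \Big], \\
\cR_6 &= \int \big[ (\tilde\chi - \chi)(\Ov q - \Pi) \Div \vU - \sigma \vu \cdot \nabla \Pi \big].
\end{align*}
\end{Lemma}

\begin{proof}
We first check that $\vU$ is admissible in \eqref{P9} and $\frac12 |\vU|^2$ in \eqref{P8}. The field $\vU^0 + \vU^2$ is Lipschitz and vanishes on $\partial \Ome$. The field $\vU^1$ is bounded and compactly supported in $\Ome$. By Lemmas \ref{LC2} and \ref{LC3},
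\[
\nabla \vU^1 \in L^\infty(0,T; L^6), \qquad \Div \vU^1 \in L^\infty((0,T) \times \Ome), \qquad \partial_t \vU^1 \in L^2(0,T; L^3).
\]
On the other hand, $m \in L^\infty(0,T;L^2)$, $m \vu \in L^2(0,T; L^{3/2})$, $m |\vu|^2 \in L^1(0,T; L^{6/5})$, and the pressure is integrable. Admissibility follows by mollification, with dominated convergence in the pressure term.

Combining the resulting identities with \eqref{P10}, we obtain, in the form integrated over $(0,\tau)$,
\begin{multline} \label{C15}
\frac{\rm d}{{\rm d} t} \int \Big[ \frac12 m |\vw|^2 + \frac{H(\vr)}{\ep^2} + Q(n) \Big] + \int \mathbb{S}(\nabla \vw) : \nabla \vw \\
\leq - \int m \vw \cdot {\rm D}_t \vU - \int \Big( \frac{p(\vr)}{\ep^2} + q(n) \Big) \Div \vU - \int \mathbb{S}(\nabla \vU) : \nabla \vw.
\end{multline}
The dissipation on the left is at least $\mu \| \nabla \vw \|_2^2$. Since $\vU^0 + \vU^1$ is a gradient,
\[
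\int \mathbb{S}(\nabla \vU) : \nabla \vw = \mu \int \curl \vU^2 \cdot \curl \vw + \nu \int \Div \vU \Div \vw.
\]
Since $m = 1 - \Ov\chi - g + \sigma + \delta n$, relation \eqref{B5} gives
\[
- \int m \vw \cdot \va = - \int \Pi \Div \vw + \int \big[ (g - \sigma - \delta n) \va - \Ov\chi \nabla \Pi \big] \cdot \vw.
\]
As $\chi = 1$ where $n > 0$, we have $\chi Q(n | \Ov n) = Q(n) - Q'(\Ov n) n + \chi \Ov q$. From \eqref{B12} and \eqref{P8},
\begin{align*}
\frac{\rm d}{{\rm d} t} \int \Big[ \frac{\ep^2}{2} \Pi^2 - \Pi \sigma \Big] &= \int \big[ \ep^2 \Pi \, \partial_t \Pi - \sigma {\rm D}_t \Pi + (1 - \tilde\chi) \Pi \Div \vu \big], \\
\frac{\rm d}{{\rm d} t} \int \big[ \chi \Ov q - Q'(\Ov n) n \big] &= \int \Big[ \tilde\chi \, \Ov q \Div \vu - \chi (n - \Ov n) \frac{q'(\Ov n)}{\Ov n} {\rm D}_t \Ov n \Big].
\end{align*}
We add these two identities to \eqref{C15} and write $\Div \vu = \Div \vw + \Div \vU$.
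\end{proof}

\begin{Lemma} \label{LC6}
For a.a. $t$ and $k = 1, \dots, 6$,
\[
|\cR_k| \aleq \cF + o(\ep^{-1}) + \big( \cF^{1/2} + o(\ep^{-1/2}) \big) \| \nabla \vw \|_2 + \ep^{1/2} \| \nabla \vw \|_2^2.
\]
\end{Lemma}

\begin{proof}
\emph{The convective term $\cR_1$.} We have ${\rm D}_t \vU - \va = \vw \cdot \nabla \vU + \vY \cdot \nabla \vU + \vb$. By \eqref{B15}, $\| m \|_{L^2(D_i)} \aleq 1$, so H\"older's inequality and \eqref{C9} give
\[
\int (1 + m) Z^2 |\vw|^2 \leq \sum_i \| 1 + m \|_{L^2(D_i)} \| Z \|_{L^{12}(D_i)}^2 \| \vw \|_{L^6(D_i)}^2 \aleq \| \nabla \vw \|_2^2.
\]
Hence $\int m |\vw|^2 |\nabla \vU| \aleq \cF + \cF^{1/2} \| \nabla \vw \|_2$. In the other two terms we split the density as in \cite{BFO}. Its bounded part contributes
\[
\int_{\{ m \leq 2 \}} m |\vw| \big( |\vY| (1 + Z) + |\vb| \big) \aleq \cF^{1/2} \big( \| \vY \|_2 + \| \vb \|_2 \big) + \| \nabla \vw \|_2 \| \vY \|_2,
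\]
which has the required form by \eqref{C6} and Lemma \ref{LC3}. By \eqref{B15}, the integral over $\{ m > 2 \}$ is bounded by a multiple of
\[
\ep^{1/2} \| \vw \|_6 \big( \| h \|_3 + \| Z \|_3 + \| \vb \|_3 \big) \aleq \| \nabla \vw \|_2 + \ep^{1/2} \| \nabla \vw \|_2^2,
\]
since $\| h \|_3 + \| Z \|_3 \aleq \ep^{-1/3}$.

\emph{The term $\cR_2$.} We use $|\va| \aleq h$, together with \eqref{C2}, \eqref{B15}, \eqref{B9}, \eqref{C5}, and \eqref{C9}:
\[
|\cR_2| \aleq \big( \cV^{1/2} + \ep^{1/2} + o(\ep^{-1/2}) + 1 \big) \| \nabla \vw \|_2.
\]

\emph{The term $\cR_3$.} By \eqref{C7}, the factor of $\Div \vw$ equals
\[
\chi (\Ov q - \nu \lambda - \Pi) + O(\one_J) + O(\ep^2).
\]
The function $\Ov q - \nu \lambda - \Pi$ is uniformly bounded and Lipschitz. By \eqref{B9}, that is, by the Rayleigh--Plesset equation, it is $o(1)$ on $\cB$. As $\chi = g$ outside $\cB$,
\[
\chi \, |\Ov q - \nu \lambda - \Pi| \aleq g \vartheta + o(1) \one_D.
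\]
Thus $|\cR_3| \aleq ( \cV^{1/2} + o(\ep^{-1/2}) ) \| \nabla \vw \|_2$.

\emph{The pressure of the liquid $\cR_4$.} On ${\rm ess}$ we have $\chi = 0$, hence $\Div \vU = \ep^2 s$. This is where the corrector $\vU^1$ is needed. By \eqref{B13}, the integrand there is $(\sigma - \ep^2 \Pi)(s + \partial_t \Pi) + O(\sigma^2)$. By \eqref{C7} and \eqref{B15}, its integral is bounded by a multiple of
\[
\cF + \ep^2 \| s + \partial_t \Pi \|_2^2 + \ep \aleq \cF + o(\ep^{-1}).
\]
On ${\rm res}$, the integrand is $O(\ep^{-2} H(\vr) + \ep^2 \chi)$ by \eqref{B14}. By \eqref{C1}, its integral is $O(\cF + \ep)$.

\emph{The pressure of the gas $\cR_5$.} We rewrite this term as
\[
\cR_5 = - \int \chi \big[ q(n) - \Ov q - q'(\Ov n)(n - \Ov n) \big] \Div \vU - \int \chi (n - \Ov n) \frac{q'(\Ov n)}{\Ov n} \big[ {\rm D}_t \Ov n + \Ov n \Div \vU \big].
\]
The first integral is $O(\cF)$ by \eqref{C12}. In the second,
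\[
{\rm D}_t \Ov n + \Ov n \Div \vU = \vw \cdot \nabla \Ov n + \big( \partial_t \Ov n + \vU \cdot \nabla \Ov n + \lambda \Ov n \big) + \Ov n \big( \lambda (\chi - 1) + \ep^2 s \big).
\]
Here $|\nabla \Ov n| \aleq \one_D$. The middle term is bounded and vanishes on the balls $B(x_i, A)$, outside of which $\chi = g \vartheta$. Also $\chi (1 - \chi) \leq \one_J$. Therefore
\[
\int \chi \, | {\rm D}_t \Ov n + \Ov n \Div \vU |^2 \aleq \| \nabla \vw \|_2^2 + \cV + \ep,
\]
and \eqref{C12} gives $|\cR_5| \aleq \cF + \cF^{1/2} \| \nabla \vw \|_2 + \ep$.

\emph{The term $\cR_6$.} Since $\vU$ is bounded and $|\nabla \Pi| \aleq h$,
\[
|\cR_6| \aleq |J| + \| \sigma \|_2 \big( \| h \|_2 + \| h \vw \|_2 \big) \aleq 1 + \ep^{1/2} \| \nabla \vw \|_2. \qedhere
\]
\end{proof}

\subsection{Conclusion by weak--strong stability}

At time zero, $\chi = \one_{G_\ep}$, so $\cV(0) = o(\ep^{-1})$ by \eqref{P15}. The kinetic and the gas parts of $\cE(0)$ are $o(\ep^{-1})$ by \eqref{P15}, \eqref{B7}, and \eqref{C6}. The integrand of the middle part is $\frac12 \ep^2 |P_{0,\ep} - \Pi|^2 + O(\ep^4)$ outside $G_\ep$ and $O(\ep^2)$ in $G_\ep$. By \eqref{B8}, we conclude that $\cE(0) = o(\ep^{-1})$.

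We add the inequalities of Lemmas \ref{LC4} and \ref{LC5}, and use Lemma \ref{LC6} and \eqref{C13}. By Young's inequality, the dissipation absorbs all terms containing $\nabla \vw$. What remains is
\[
\cF(\tau) \aleq o(\ep^{-1}) + \int_0^\tau \cF \dd t \quad \mbox{for a.a.}\ \tau \in (0,T).
\]
Gr\"onwall's lemma yields
\begin{equation} \label{C16}
\ep \cF \to 0 \ \mbox{in}\ L^\infty(0,T).
\end{equation}

It remains to read off the assertions of the theorem. By \eqref{C3},
\[
\| g \|_1 \aleq (N \cV)^{1/2} + \cV = o(\ep^{-1}).
\]
As $n - n^* = \chi (n - \Ov n) + \Ov n g$, it follows that $\| n - n^* \|_2^2 = o(\ep^{-1})$. Moreover, $g = 1$ on $\{ n > 0 \} \setminus \cB$, and $|n - n^*| \gtrsim 1$ on $\cB \setminus \{ n > 0 \}$. This proves \eqref{P16}.

Next, $\int m |\vY|^2 \aleq \cV + 1$ by \eqref{C6} and \eqref{B15}. Hence $\int m |\vu - \vU^0|^2 = o(\ep^{-1})$. Since $\int m \aleq \ep^{-3}$, \eqref{P17} follows from \eqref{B7}. Using \eqref{B8}, \eqref{B15}, and \eqref{C1}, we also get
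\[
\| m \vu - \ep \nabla_y \phi \|_1 \aleq \int m |\vu - \vU^0| + \int (\chi + |\sigma| + \delta n) h + \| \vU^0 - \ep \nabla_y \phi \|_1 = o(\ep^{-2}).
\]
Finally, \eqref{B13}, \eqref{B14}, and \eqref{C12} give
\[
\Big\| \frac{p(\vr)}{\ep^2} + q(n) - \Pi \Big\|_1 \aleq \frac{1}{\ep^2} \int_{\rm ess} |\sigma - \ep^2 \Pi| + \frac{1}{\ep^2} \int H(\vr) + \int \chi + \cF \aleq \ep^{-5/2} \cF^{1/2} + \ep^{-1} = o(\ep^{-3}).
\]
By \eqref{B8}, we may replace $\Pi$ by $P$. In the variable $y$, the last two estimates are \eqref{P18}. Theorem \ref{TP1} is proved.

\section{Applications}
\label{A}

We first record that the target system has classical solutions.

\begin{Lemma} \label{LA1}
Let $q \in C^\infty(0,\infty)$. Let $f$, $M$, $R(0)$, $\partial_t R(0)$ belong to $\mathcal{Y} = C(\Xi; W^{3,2}(\Omega))$, with $M$ and $R(0)$ bounded away from zero. Let $\phi(0)$ and $\partial_t \phi(0)$ be smooth and constant near $\partial \Omega$.

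Then, for every $\nu \geq 0$, system \eqref{P11}, \eqref{P12} has a classical solution on an interval $[0, T_{\max}(\nu))$. If $T < T_{\max}(0)$, then $T < T_{\max}(\nu)$ for small $\nu$, and $(R, P, \nabla_y \phi)$ converges uniformly on $[0,T]$ to the solution with $\nu = 0$ as $\nu \to 0$.
\end{Lemma}

\begin{proof}
Let $\mathcal{H}^k$ be the domain of $(1 - \Delta_y)^{k/2}$ with Neumann conditions. We regard the system as an evolution equation for
\[
(\phi, \partial_t \phi, R, \partial_t R) \in \mathcal{H}^4 \times \mathcal{H}^3 \times \mathcal{Y} \times \mathcal{Y}.
\]
The wave operator generates a group on the first two factors. The space $W^{3,2}(\Omega)$ is an algebra embedded in $C^1(\Ov\Omega)$, and $\mathcal{S}$ is supported in $K$. The remaining terms therefore define a map that is locally Lipschitz on $\{ \min R > 0 \}$ and affine in $\nu$. The contraction principle gives a maximal solution that depends continuously on $\nu$. It is classical by Sobolev's embedding.
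\end{proof}

\subsection{Well separated bubbles}

Suppose that $|y_i - y_j| \gtrsim \ep^{1/3}$ for $i \ne j$, as for points of a lattice. At most $C z^3/\ep$ other centres lie within distance $z$ of $y_i$. Summing over dyadic shells, we see that the sum in {\bf (B2)} is $O(\ell^2)$. Every such cloud that satisfies {\bf (B1)} is therefore admissible.

\subsection{Randomly placed bubbles}

\begin{Proposition} \label{PA1}
Let $f$ be as in Definition \ref{DP1}, with $f_* = \int f \dd y \dd \xi > 0$. Let $(y_i, \xi_i)_{i \geq 1}$ be independent with law $f_*^{-1} f \dd y \dd \xi$, and let $N(\ep) = \lfloor f_*/\ep \rfloor$. Then the cloud is almost surely admissible.
\end{Proposition}

\begin{proof}
Condition {\bf (B1)} is the law of large numbers. The law of $y_i$ has a bounded density, so
\[
{\rm Prob} \Big\{ \min_{j < k} |y_j - y_k| \leq k^{-3/4} \Big\} \aleq k^{-5/4}.
\]
By the Borel--Cantelli lemma, almost surely $\min_{j < k \leq N} |y_j - y_k| \geq c N^{-3/4}$ for all $N$, with a random $c > 0$.

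Let $z_N = N^{-1/3} \log N$, and consider the cubes of the grids with sides $2^k z_N \leq 1$, $k \geq 0$. By Chernoff's bound, a given cube of side $z$ contains more than $C N z^3$ of the first $N$ centres with probability at most $e^{- \log^3 N}$, provided $C$ is large. Only $O(N)$ of these cubes meet $K$. Almost surely for large $N$, therefore, every ball of radius $z \geq z_N$ contains $O(N z^3)$ centres.

We treat the centres within distance $z_N$ of $y_i$ separately and sum the others over dyadic shells. The sum in {\bf (B2)} is then $O(N^{-1/4} \log^3 N + \ell^2)$.
\end{proof}

\subsection{The inviscid equations}

The basic model in \cite{CMPT} has no damping. It is reached if the viscosity vanishes slowly. Note that well--preparedness involves only the initial values of $(\phi, \partial_t \phi, R, \partial_t R)$, and so does not depend on $\nu$.

\begin{Corollary} \label{CA1}
In the situation of Lemma \ref{LA1}, let $(\phi, R)$ be the solution with $\nu = 0$, and let $T < T_{\max}(0)$. Fix an admissible cloud with density $f$ and well--prepared initial data. Then there is a function $\mu(\ep) \to 0$ such that all weak solutions of \eqref{P2}--\eqref{P4} with $\mu = \mu(\ep)$, $\eta = 0$ satisfy \eqref{P16} and \eqref{P18}.
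\end{Corollary}

\begin{proof}
For large $k$, let $(\phi_k, R_k)$ be the solution on $[0,T]$ corresponding to $\mu = 1/k$, $\eta = 0$. The estimates of Section \ref{C} do not depend on the choice of the weak solution. Hence there is a sequence $\ep_k \searrow 0$ such that, for $\mu = 1/k$ and $\ep \leq \ep_k$, the errors in \eqref{P16} and \eqref{P18} relative to $(\phi_k, R_k)$ are at most $1/k$.

Replacing $(\phi_k, R_k)$ by $(\phi, R)$ changes these errors by quantities that tend to zero as $k \to \infty$, uniformly in $\ep$. This follows from Lemma \ref{LA1} and $\ep N \aleq 1$. It suffices to set $\mu(\ep) = 1/k$ for $\ep_{k+1} < \ep \leq \ep_k$.
\end{proof}

\end{document}
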